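# Local distribution of the number of nodal domains of a random wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** The percolation model of Bogomolny and Schmit predicts that the number of nodal domains of a random wave in a region of size $R$ takes each of its likely values with probability of order $1/R$. We work with the wave itself and prove that no value has probability above $R^{-1+\epsilon}$. We also prove that these probabilities vary slowly on all scales below $R^{1-\epsilon}$, and that the count is equidistributed modulo every $q\le R^{1-\epsilon}$.

---

In [1] Bogomolny and Schmit take up a question raised in [2]. Consider the Gaussian random wave [3]

$$\Psi(x)=\sum_{m\in\mathbb Z}C_mJ_{|m|}(|x|)e^{im\phi},\qquad C_{-m}=\overline{C_m},\tag{1}$$

normalized to have covariance $J_0(|x-y|)$. How is the number $n$ of its nodal domains in a large region distributed? They replace the nodal pattern by a checkerboard whose crossings are resolved by independent coins. For this model they find that $P(n=k)$ has a Gaussian profile near its maximum, with

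$$\bar n=\bar N\,\frac{3\sqrt3-5}{\pi},\qquad \sigma^2=\bar N\Big(\frac{18}{\pi^2}+\frac{4\sqrt3}{\pi}-\frac{25}{2\pi}\Big),\tag{2}$$

where $\bar N$ is the area divided by $4\pi$. Below, $n$ counts the nodal domains whose closure lies in the open disc $B(0,R)$. The model then predicts that $P(n=k)$ is at most of order $1/R$, and that it changes appreciably only when $k$ moves by an amount of order $R$.

For the wave itself much less is known. Nazarov and Sodin proved that $n/R^2$ has a positive limit [4], which simulations place about 5% below (2) [5]. For the analogous problem on the sphere they showed that the variance grows at least like a small power [6]. The sharper lower bounds of [7] exclude the nodal level, and [8] gives $\operatorname{Var}n\le CR^{7/2}$. Central limit theorems are known for fields with rapidly decaying correlations [9], and a local limit theorem for independent percolation [10]. These do not apply to (1), whose correlations decay like $|x|^{-1/2}$.

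This letter proves both predicted properties for the function (1), up to an arbitrarily small power. With $\gamma=10^{-3}$, for every $\epsilon>0$ and all integers $k,j$,

$$P(n=k)\le C_\epsilon R^{-1+\epsilon},\tag{3}$$

$$|P(n=k+j)-P(n=k)|\le C_\epsilon R^{\epsilon}\big(|j|R^{-2}+R^{-1-\gamma}\big).\tag{4}$$

The difficulty is that the model has about $R^2$ independent coins, whereas the wave has only about $R$ relevant coefficients. Changing any of them may reconnect domains everywhere. We therefore keep the wave fixed and move the disc. The number of small domains inside it then oscillates like noise, and the large domains enter and leave too seldom to cancel this noise.

We begin with notation. Fix a sufficiently small $\kappa>0$, put $\delta=R^{-\kappa}$, and let $R$ be large. A quantity is *negligible* if it is $O(R^{-A})$ for every $A$. An event holds *w.o.p.* if its complement has negligible probability. We write $X\prec Y$ if $|X|\le R^\theta Y$ w.o.p. for every fixed $\theta>0$. Bounds are uniform in deterministic parameters, so polynomially many can be used at once. All counts are capped at $R^3$, which by the Faber–Krahn inequality does not affect $\Psi$. The *centre* of a domain is the centre of its bounding box.

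Let $d=200/\gamma^2$. Choose smooth even functions $\chi_1,\dots,\chi_d$ on the circle of directions, each with mean square 1. Their supports are disjoint pairs of antipodal arcs within angle $\pi/8$ of the diagonal. We split the wave into independent stationary Gaussian waves,

$$\Psi=\Psi_0+\delta(g_1+\dots+g_d),\tag{5}$$

where $g_j$ has spectral density $\chi_j^2$ and $\Psi_0$ has density $1-\delta^2\sum\chi_j^2$. Five standard facts will be used.

**(A)** The Cameron–Martin norm of $h=\sum h_mJ_{|m|}(|x|)e^{im\phi}$ is given by $\|h\|^2=\sum|h_m|^2$ and does not depend on the origin. Integrating $J_m^2$ gives, for $L\ge1$,

$$cL\sum_{|m|\le L/2}|h_m|^2\le\int_{B(0,L)}h^2\le CL\|h\|^2 .$$

**(B)** On $B(0,10R)$ the fields in (5) and their first three derivatives are at most $\log R$ w.o.p. By Jensen's formula, the number of zeros of $\Psi$ or $\Psi_0$ on a unit segment has bounded moments of every order. By Crofton's formula, so has the nodal length in a unit disc. Both are therefore $\prec1$.

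**(C)** Take a fixed number $p$ of points whose mutual distances are bounded below. The values of $(\Psi_0,\nabla\Psi_0)$ there have uniformly nondegenerate covariance. Indeed, a linear relation would give a first-order distribution on these points whose Fourier transform vanishes on the circle. By Rellich's lemma it would be $(\Delta+1)v$ with $v$ supported at the same points, which forces $v=0$. Uniformity follows from compactness and the decay of $J_0$.

Call a unit square *$\eta$-singular* for $f$ if $|f|+|\nabla f|\le\eta$ somewhere in it. For a circular arc of length at most 1, use the tangential derivative in place of the gradient. An $\eta$-net has $O(\eta^{-2})$ points in the first case and $O(\eta^{-1})$ in the second, and each point carries three or two conditions. Hence, for $\eta\ge R^{-C}$, the probability that $p$ separated squares or arcs are all $\eta$-singular is $\prec\eta^p$. A different field may be used on each, provided it equals $\Psi_0$ plus a field independent of $\Psi_0$ with the derivative bounds of (B).

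**(D)** Suppose $|f|+|\nabla f|\ge\eta$ and $|h|+|\nabla h|\le\eta/10$ within distance 1 of a nodal arc of $f$. Put $f_s=f+sh$. The flow with velocity $-h\nabla f_s/|\nabla f_s|^2$ carries the arc to a nodal arc of $f+h$, and moves points by at most $2\sup|h|/\eta$.

By (C), a negligible $C^1$ perturbation therefore moves the nodal lines of $\Psi$ negligibly, and w.o.p. it changes none of the counts used below. Borderline positions are excluded by stationarity. Other thresholds, such as dyadic bounds on the diameter, are adjusted by a bounded factor so that the density of domains within $s$ of the threshold is $O(s)$. The weak maximal inequality allows this.

**(E)** Let $b$ be a function on the unit circle with $i$-th derivative $O(\alpha^{-i})$, vanishing within angle $\alpha$ of $\pm x$. Integration by parts gives $\int e^{ix\cdot\xi}b(\xi)\,d\xi=O((|x|\alpha^2)^{-A})$. Thus a wave is correlated only along the directions in its spectrum.

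If the covariances of a wave between several groups of discs are negligible, its restrictions to the groups can be coupled to independent copies with negligible $C^1$ error. To see this, apply the inequality $\|\Sigma^{1/2}-\Sigma'^{1/2}\|_{\rm HS}^2\le\|\Sigma-\Sigma'\|_{\rm tr}$ [11] to the covariance operators in a Sobolev space. By (D), the restrictions may then be treated as independent when counting domains.

The first step is to show that large domains are slightly rarer than the nodal length alone implies. The subdivision below follows an idea of Aizenman and Burchard [12].

**Lemma 1.** *For $1\le\ell\le L\le3R$, the number of nodal domains of diameter at least $\ell$ inside a given disc of radius $L$ is $\prec L^2\ell^{-1-\gamma}$.*

*Proof.* We first show that a given $3s\times s$ rectangle, with $s\ge10$, is crossed lengthwise by $\prec s^{5/6}$ disjoint nodal arcs.

Suppose there are at least $\nu$ such arcs with probability $R^{-A}$. The same holds for the rectangle turned by a right angle about its centre. Put $\eta=s^{-1/3}$. By (B), (C) and high moments, we may add to both events that zeros are regular, that nodal lengths in unit discs are at most $R^\theta$, and that at most $R^\theta s^{5/3}$ unit lattice squares near the rectangles are $\eta$-singular.

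By Gaussian isoperimetry [13], two events of probability at least $R^{-A}/2$ contain functions $f$ and $f+h$ with $\|h\|^2\le C\log R$. Mark the squares that are $\eta$-singular for $f$, and those on which $|h|+|\nabla h|$ exceeds $\eta/10$ somewhere. By (A) and elliptic estimates, $O(R^\theta s^{5/3})$ squares are marked.

Each crossing arc $\Gamma$ of $f$ meets each crossing arc $\Gamma'$ of $f+h$. The flow (D) fixes the meeting point, since $h=0$ there. Follow $\Gamma$ from this point until it comes within distance 2 of a marked square. Its image under the flow runs along $\Gamma'$, whose ends are far from the first rectangle. So we stay close to the second rectangle, and must stop before $\Gamma$ ends. Thus some marked square is within distance 3 of both arcs. A square is this close to only $O(R^\theta)$ arcs of each family, so $\nu^2\le CR^{3\theta}s^{5/3}$, as required.

Now take the domains with diameter between $\ell$ and $2\ell$ and centre in a square of side $\ell$. On the outer boundary of each, select an arc whose chord is at least $\ell$. Call an arc with ends $a,b$ *straight* if $|y-a|+|y-b|\le1.001|a-b|$ at all its points. An arc that is not straight can be cut in two so that the chords satisfy $D_1+D_2>1.001D$. Then

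$$D_1^{1+\gamma}+D_2^{1+\gamma}\ge2^{-\gamma}(D_1+D_2)^{1+\gamma}\ge D^{1+\gamma}.$$

Cut until every piece is straight or has chord below 100. This terminates because lengths are finite.

By (B), the short pieces contribute $\prec\ell^2$ to $\sum D^{1+\gamma}$. A straight piece with chord of order $D$ crosses one of $O(\ell^2/D^2)$ fixed rectangles with $s\asymp D$. There are therefore $\prec\ell^2D^{-7/6}$ such pieces, and all straight pieces together also contribute $\prec\ell^2$. Each domain contributes at least $\ell^{1+\gamma}$, so there are $\prec\ell^{1-\gamma}$ domains. Sum over squares and dyadic diameters. ∎

The second step is to show that the large domains cannot undo the local reconnections. As in [6], we use the near-zero saddles of $\Psi_0$. The weighting of clusters comes from [14], and inequality (10) is a Gaussian version of the argument of Schramm and Steif [15].

**Lemma 2.** *Let $U$ be a disc of radius $\rho=\delta^{-3/\gamma}$, and let $n_U$ be the number of nodal domains inside it. There is a random variable*

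$$G=\sum_{x\in T}\prod_{j=1}^d g_j[x]\qquad\text{with}\qquad EG^2\prec\delta\rho^2,\quad E[n_UG]\ge c\,\delta\rho^2 .$$

*Here $T$ is a separated subset of the concentric disc $\frac12U$, and $g_j[x]$ is a linear combination of values of $g_j$ at separated points within $2/\delta$ of $x$. The points and the bounded coefficients depend only on $\Psi_0$.*

*Proof.* Start from the checkerboard wave $\sin(x_1/\sqrt2)\sin(x_2/\sqrt2)$. By (C) there is a wave that vanishes with its gradient at the origin and equals $-1$ at the other crossings in $B(0,21)$. Adding a small multiple of it gives a wave $f_*$ with exactly one singular zero in $B(0,20)$. This zero is a nondegenerate saddle, the double point of a nodal figure eight.

For independent standard normals $\zeta_j$, the function $E[1_{\{s+\sum\zeta_j<0\}}\prod\zeta_j]$ is the $d$-th derivative in $s$ of $P(s+\sum\zeta_j<0)$. Fix a bounded interval $I$ on which it exceeds a positive constant. Put $\eta=\delta\log^2R$. Call $x\in\frac12U$ a *switch* if:

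- $\nabla\Psi_0(x)=0$ and $\Psi_0(x)\in\delta I$;
- $\Psi_0(x+\cdot)$ is within a small fixed distance of $f_*$ in $C^2(B(0,20))$;
- $|\Psi_0|+|\nabla\Psi_0|>\eta$ at all distances between 1 and $2\delta^{-1/4}$ from $x$.

The wave $f_*$ lies in the support of $\Psi$ conditioned on $\Psi(0)=\nabla\Psi(0)=0$. So the Kac–Rice formula gives density at least $c\delta$ for points satisfying the first two conditions. By (C), the third removes a density $\prec\delta^{3/2}$, and there are $\prec\delta\rho^2$ switches.

*Construction of $G$.* Tile the plane by blocks of side $1/\delta$. In each block form the matrix $\mathsf J=(J_0(x-y))$ indexed by its switches. By (C) and $J_0(s)^2\le C/s$, we have $E\operatorname{tr}\mathsf J^2\prec1/\delta$. Let $\Pi$ project onto the eigenvalues above $\Lambda=\delta^{-\gamma/2}$, and define

$$h[x]=h(x)-\sum_y\Pi_{xy}h(y).$$

The functional $h\mapsto h(x)-h[x]$ has squared norm $(\Pi\mathsf J)_{xx}$. These numbers sum to at most $\operatorname{tr}\mathsf J^2/\Lambda$. Let $T$ consist of the switches with $(\Pi\mathsf J)_{xx}\le\delta^{\gamma/4}$. Markov's inequality gives $E|T|\ge c\delta\rho^2$.

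In one block, $\sum_xh[x]^2\le\Lambda\|h\|^2$. With negligible error we may first truncate the Bessel series of $h$ about the centre of the block at $|m|\le2/\delta$. Apply the lower bound of (A) to each block and the upper bound to their union. This gives

$$\sum_{x\in T\cap B(z,\ell)}h[x]^2\le C\Lambda\,\ell\delta\,\|h\|^2\qquad(\ell\ge1/\delta).\tag{6}$$

Now condition on $\Psi_0$. For $x,y\in T$ we have $E\,g_j[x]g_j[y]=1_{x=y}+O(\delta^{\gamma/8})$. Our choice of $d$ ensures $\delta^{\gamma(d-1)/8}\le\rho^{-8}$. Hence the products over all $j$, or over all $j$ but one, have a Gram matrix of bounded norm. In particular $EG^2\prec\delta\rho^2$.

*Decomposition of the count.* Call a unit lattice square *active* if it contains either of the following:

- a point of $\overline U$, at distance at least 1 from the switches, where $|\Psi_0|+|\nabla\Psi_0|\le\eta$;
- a point of $\partial U$ where the same bound holds with the tangential derivative.

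Enlarge the active squares to $5\times5$ squares, and call the components of their union *patches*. By (C) there are $\prec\delta\rho^2$ patches, each of diameter $\prec1$. They lie at distance at least $\delta^{-1/4}$ from the switches.

To *read* a patch means to observe the Bessel coefficients of $g=\sum g_j$ about one of its points, up to order $\log R$ times its diameter. Each observation carries an independent Gaussian error of standard deviation $R^{-100}$. These $\prec1$ numbers give an approximation $\hat g$ on the patch, with $C^1$ error below $R^{-99}$ w.o.p. Put

$$\tilde\Psi=\Psi_0+\delta\omega\hat g,$$

where the cutoff $\omega$ has bounded gradient, equals 1 near the active squares, and is supported in the interior of the patches.

Interpolate linearly between $\Psi$ and $\tilde\Psi$. On the active squares, (C) excludes singular zeros and tangencies to $\partial U$, except with probability $R^{-90}$. Events this rare contribute $o(1)$ below. Elsewhere the perturbation of $\Psi_0$ is much smaller than $\eta$, so the topology can change only at the switches. A resolved figure eight gives two ovals or one, according to the sign at its saddle. Therefore

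$$n_U=\tilde n_U+\sum_{y\ \rm switch}\beta_y+\text{const},\tag{7}$$

where $\tilde n_U$ is the count for $\tilde\Psi$, and $\beta_y$ indicates that $\Psi$ is negative at its saddle near $y$. Constants depend only on $\Psi_0$, so they are orthogonal to $G$. By (D), Lemma 1 also applies to the large domains of $\tilde\Psi$ in $U$.

The zeros of $\Psi_0$ cut the patch boundaries into arcs. Place a *seed* in each arc. By (B) there are $\prec\delta\rho^2$ seeds. A domain of $\tilde\Psi$ without seeds either avoids all patches, and is then determined by $\Psi_0$, or lies inside one patch. Let $n_{\mathcal P}\le\rho^2$ count the domains in $U$ lying inside the patch $\mathcal P$.

Classify the remaining domains inside $U$ by dyadic parameters $k$ and $\ell$. A domain has type $(k,\ell)$ if its number of seeds is in $[k,2k)$ and $\ell$ is the first dyadic scale, starting from $1/\delta$, that bounds its diameter. If the domain through a seed $s$ has this type, let $\Phi_{s,k,\ell}$ be the reciprocal of its number of seeds. Otherwise let it be zero. Then

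$$\tilde n_U=\text{const}+\sum_{\mathcal P}n_{\mathcal P}+\sum_{s,k,\ell}\Phi_{s,k,\ell}.\tag{8}$$

To compute $\Phi_{s,k,\ell}$, explore the domain from $s$ within $B(s,\ell)$, reading each patch when it is reached. Every patch reached supplies a new seed of the domain. So $2k$ adaptive readings suffice.

In such an exploration the successively orthonormalized observations are independent standard normals. Given them, the orthogonal part of the noise keeps its original law.

*The main term.* For $x\in T$, the saddle value of $\Psi$ near $x$ is $\Psi_0(x)+\delta g(x)+O(\delta^2\log^2R)$. By the choice of $I$,

$$E\Big[\beta_x\prod_jg_j[x]\ \Big|\ \Psi_0\Big]\ge c.\tag{9}$$

These terms contribute at least $c\delta\rho^2$ to $E[n_UG]$. It remains to bound the others.

*Short explorations.* Fix $x\in T$. Let $\Phi$ be one of the $n_{\mathcal P}$, a $\Phi_{s,k,\ell}$ with $k\le\delta^{-\gamma}$, or a $\beta_y$ with $y\ne x$. The last is computed by reading a unit disc around $y$. In each case at most $2\delta^{-\gamma}$ readings are made, all at distance at least $\delta^{-1/4}$ from $x$.

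For any such set of readings, smoothly remove from the spectral representation of $g_j(x)$ arcs of length $\alpha=\delta^{1/12}$ around their directions. The removed part has variance $O(\alpha\delta^{-\gamma})$. By (E), the rest has negligible covariance with the observations. Their covariance matrix is at least $R^{-200}$ because of the added errors. So the projection of $g_j[x]$ onto their span has norm $O(\delta^{\gamma/8})$.

The conditional mean of $g_j[x]$ during the exploration is thus a martingale with Gaussian steps and total conditional variance $O(\delta^{\gamma/4})$. Its $L^d$ norm is $O(\delta^{\gamma/8})$. The conditional covariances between different $j$ are $O(\delta^{\gamma/4})$. Wick's formula and Hölder's inequality give

$$\Big|E\Big[\Phi\prod_jg_j[x]\Big]\Big|\le C\rho^2\delta^{\gamma d/8}\le C\rho^{-6}.$$

There are $\prec\rho^4$ pairs $(\Phi,x)$, so their total contribution is $o(1)$.

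*Long explorations.* Let $k>\delta^{-\gamma}$. If $|x-s|>\ell R^\theta$, the directions from the block of $x$ to $B(s,2\ell)$ stay away from the support of some $\chi_j$. By (E), the term of $G$ indexed by $x$ then has negligible correlation with $\Phi_{s,k,\ell}$. Let $G'$ be the sum of the other terms.

If an exploration makes at most $q$ scalar observations and generates the $\sigma$-field $\mathcal F$, then

$$E\big[E(G'|\mathcal F)^2\big]\le q\,\sup_{|e|=1}E(\partial_eG')^2,\tag{10}$$

where $e$ ranges over unit directions in the Gaussian space of the noise. To prove this, write $G'$ as the Wiener chaos of a symmetric $d$-tensor $\mathsf A$, so that $EG'^2=d!\|\mathsf A\|^2$. Let $\mathsf P$ project onto the observed directions. Given $\mathcal F$, the part of $G'$ of top degree has tensor $(1-\mathsf P)^{\otimes d}\mathsf A$. Hence

$$\operatorname{Var}(G'|\mathcal F)\ge d!\,\|(1-\mathsf P)^{\otimes d}\mathsf A\|^2\ge EG'^2-d\cdot d!\,\|(\mathsf P\otimes1)\mathsf A\|^2 .$$

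The subtracted term is the sum of the quadratic form $e\mapsto E(\partial_eG')^2$ over an orthonormal basis of the range of $\mathsf P$. Averaging gives (10).

Here $q\prec k$. Also $\partial_eG'=\sum_{j,x}h_j[x]\prod_{i\ne j}g_i[x]$ with $\|h_j\|\le C$. By (6) and the Gram bound, the right side of (10) is $\prec k\Lambda\ell\delta$, since $\theta$ is arbitrary.

Let $\nu$ be the number of domains of type $(k,\ell)$. Then $\sum_s\Phi_{s,k,\ell}^2\le\nu/k$. Moreover $\ell\nu\prec\delta^\gamma\rho^2$. On the lowest scale this follows by counting seeds, and on the other scales from Lemma 1. The Cauchy–Schwarz inequality gives

$$\Big|E\sum_s\Phi_{s,k,\ell}\,G\Big|\prec(k\Lambda\ell\delta)^{1/2}\Big(\delta\rho^2\,\frac{E\nu}k\Big)^{1/2}\prec\delta^{1+\gamma/4}\rho^2 .$$

There are $O(\log^2R)$ types, so (9) dominates. ∎

We now move the disc. Fix $0<t\le\pi$ and put $K=4/\gamma$. For a cutoff $r$, define an area $a$ and a width $u$ by

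$$t^2a=\delta^{3/5},\qquad u=a/r .$$

Choose $r\asymp R\delta^5$ or $r\asymp R\delta^{5+3K}$ so that $u\notin[\delta^K,\delta^{-K}]$. One of the two choices always works. Assume for now that $u/\delta\le r/2$.

Let $S(z)$ count the domains of diameter at most $r$ inside $B(z,R)$. For a fixed $p$ consider

$$Y=\sum_{l=1}^{2p}\sigma_lS(z_l),\qquad\sigma_l=\pm1,\quad\sum_l\sigma_l=0,\quad|z_l|\le r,\tag{11}$$

where $z_1$ is *isolated*: $|z_1-z_l|\ge u/\delta$ for $l\ne1$. By isotropy we may assume that each $z_1-z_l$ has vertical component at least $c_p|z_1-z_l|$ in modulus.

Let $x_0$ lie on $\partial B(0,R)$ within angle $\delta^{1/4}$ of the top. The vertical wave number is a coordinate on the supports of $\chi_1$ and $\chi_2$. We may therefore write, for $j=1,2$,

$$g_j(x)=\int q_j(x-x_0-se_2)\,dW_j(s),$$

with one-dimensional white noises $W_j$. By (E), $q_j$ decays rapidly outside a double cone slightly wider than the support of $\chi_j$.

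Call the contribution of $|s|\le100r$ the *inner part* of $g_j$ at $x_0$. It is negligible at distances above $Cr$ from the cone with vertex $x_0$. The contribution of $|s|>99r$ is negligible on $B(x_0,10r)$. Let $\Delta_j$ denote a quantity minus its value after the inner part has been resampled. Finally put $\langle X\rangle=\|1-e^{itX}\|_{L^2}$.

**Lemma 3.** $\langle\Delta_1\Delta_2Y\rangle^2\ge\delta^{5/3}$.

*Proof.* The functional $\langle\cdot\rangle$ is subadditive, and

$$\langle X\rangle\le t\|X\|_2,\qquad\langle X\rangle^2\ge c\,(t^2EX^2-t^6EX^6).\tag{12}$$

A resampling on a subinterval is the difference of two resamplings on the whole interval, as one sees by passing through a fresh third sample. So shortening both intervals increases $\langle\Delta_1\Delta_2Y\rangle$ by a factor of at most 4.

Let $Y'$ be $Y$ with all discs raised by $u$. By stationarity, raising both the discs and the interval leaves $\langle\Delta_1\Delta_2Y\rangle$ unchanged. From now on we resample only on $|s|\le99r$, which lies in both the original and the raised interval.

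Let $V$ be the part of $Y'-Y$ due to domains centred within $Cr$ of $x_0$. Any other domain misses one of the two cones, so its contribution is annihilated by $\Delta_1\Delta_2$ w.o.p. For $j\ge3$ let $\Delta_j$ resample all of $g_j$, and put

$$Z=\Delta_1\cdots\Delta_dV .$$

Then $\langle Z\rangle$ is at most $2^{d+1}$ times the original $\langle\Delta_1\Delta_2Y\rangle$, up to a negligible error. It suffices to prove $\langle Z\rangle^2\ge\delta^{8/5+o(1)}$.

Say that a domain is in *layer* $l$ if it enters the $l$-th disc when that disc is raised. Thus $V$ counts layer $l$ with sign $\sigma_l$. For a given shape, the possible centres of such a domain fill a band of vertical width $u$ and area $O(a)$. Its greatest distance from $z_l$ lies in $[R,R+u]$. Since $z_1$ is isolated, a domain in layer 1 is in no other layer.

Consider domains of diameter at most $\ell$, grouped by the square of side $\ell$ containing their centre. This splits their contribution to $Z$ into pieces, which obey the following rule.

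$(*)$ *A product of at most six pieces has negligible mean if one square is farther than $\ell R^\theta$ from all the others.*

Indeed, for some $j\ge3$ the support of $\chi_j$ stays away from the directions to all the other squares. By (E), we may exchange $g_j$ with its resampled copy near the distant square alone. This reverses the sign of the product.

For diameters of order $\ell$, Lemma 1 allows $\prec\ell^{1-\gamma}$ domains per square. By stationarity, the expected number in all layers is $\prec a\ell^{-1-\gamma}$. So $(*)$ bounds the second moment at this scale by $R^{o(1)}a\ell^{-2\gamma}$. Write $Z=Z_\le+Z_>$ according as the diameter is at most or above a threshold $\ell_0$. Summing over scales,

$$t\|Z_>\|_2\prec\delta^{3/10}\ell_0^{-\gamma}.\tag{13}$$

*Wide layers: $u>\delta^{-K}$.* Take $\ell_0\asymp\delta\rho$. At each scale $\ell\le\ell_0$ there are $O(a/\ell^2)$ pieces, each $\prec\ell$. Hence $(*)$ gives $EZ_\le^6\prec a^3$.

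Place $\asymp a/\rho^2$ disjoint discs $U$ of radius $\rho$ in the part of $B(x_0,10r)$ where $R+u/4<|x-z_1|<R+u/2$. Every domain inside one of them is in layer 1. Let $G_U$ be given by Lemma 2, and put $H=\sum_UG_U$. By (E), $EH^2\prec\delta a$. Since $H$ is linear in each $g_j$, we have $E[Z_\le H]=E[V_\le H]$ up to a negligible error.

Domains of diameter at most $\ell_0$ that are not inside $U$ lie at distance at least $\rho/3$ from $\frac12U$. Applying (E) to each square of side $\ell_0$ and each term of $G_U$ shows that their correlation with $G_U$ is negligible. By Lemma 1, the domains inside $U$ of diameter above $\ell_0$ number $\prec\rho\delta^{2-\gamma}$. Omitting them changes $E[n_UG_U]$ by $o(\delta\rho^2)$.

Thus $|E[Z_\le H]|\ge c\delta a$, and so $EZ_\le^2\ge\delta^{1+o(1)}a$. By (12),

$$\langle Z_\le\rangle^2\ge\delta^{8/5+o(1)}-\delta^{9/5-o(1)} .$$

The error (13) is $\prec\delta^3$, which settles this case.

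*Thin layers: $u<\delta^K$.* Call a domain *plain* if its diameter is at most $C_0$ and its outer boundary is at distance at least $c_0$ from the rest of the nodal set. Bounded domains have positive density [4], so plain ones do too, for suitable constants. Let $X$ count the plain domains of layer 1 centred in $B(x_0,5r)$. Then $EX\asymp a$.

Cut the circles $\partial B(z_l,R)$ into arcs of length about $c_0/10$. At its farthest point from $z_l$, a domain of layer $l$ makes an arc singular at level $Cu\log R$. By (B), only $\prec1$ domains correspond to one arc.

The variable $Z$ involves $2^d$ copies of the wave. Consider pairs consisting of a domain counted by $X$ in one copy and any other layer domain, in the same or another copy. For two given separated arcs, the expected number of pairs is $\prec u^2$ by (C). If the arcs are not separated, plainness forces the copies to differ. The value and tangential derivative of one copy then have conditional covariance at least $c\delta^2$ given the other. The net argument of (C) gives the bound $\prec u^2\delta^{-2}$.

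Suppose first that $t\ge\delta^{1/10}$, so that $a\le\delta^{2/5}$. The expected total number of pairs is $\prec a^2+au\delta^{-2}$, hence $o(a)$. So with probability at least $ca$ there is exactly one layer domain among all the copies, and then $Z=\pm1$. Therefore $\langle Z\rangle^2\ge ct^2a=c\delta^{3/5}$.

Suppose next that $t<\delta^{1/10}$, and take $\ell_0\asymp\delta^{-1/100}$. Put $H=\Delta_1\cdots\Delta_dX$. Its pieces also obey $(*)$, so $EH^2\prec a$. In $E[Z_\le H]$ only nearby squares matter. A domain paired with itself gives $2^d\sigma_1EX$ in total, and the other pairs give $\prec a\ell_0u\delta^{-2}$. Hence $EZ_\le^2\ge aR^{-o(1)}$.

There are $O(r/\ell_0)$ pieces of $Z_\le$, each $\prec\ell_0$. By (C), any $q$ well separated pieces are all nonzero with probability $\prec(\ell_0u)^q$. In view of $(*)$ only $q\le3$ occurs in the sixth moment, so

$$t^6EZ_\le^6\prec t^6\ell_0^6(a+a^3)\prec\delta^{0.94}.$$

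By (12) and (13), $\langle Z\rangle^2\ge\delta^{3/5+o(1)}$. ∎

Lemma 3 extracts a little randomness from one place on the boundary. Because the boundary is curved, no straight line passes through three such places, and their effects multiply.

**Lemma 4.** *For $Y$ as in (11), $Ee^{itY}$ is negligible.*

*Proof.* Let $M=\lfloor\delta^{-7/4}\rfloor$. Place $x_1,\dots,x_M$ on $\partial B(0,R)$ at angles $i\delta^2$ from the top. Since $M\delta^2\to0$, we can write

$$\Psi=\Psi_1+\delta\sum_{i=1}^M(g_{1,i}+g_{2,i}),$$

where the $g_{j,i}$ are independent copies of $g_j$, and $\Psi_1$ is an independent wave with smooth positive spectral density. Take the inner part of $g_{j,i}$ at $x_i$. Let $\Psi_*$ be the wave with all inner parts removed, and let $\Delta_j$ now resample the inner parts of all the $g_{j,i}$ together. Two applications of the Cauchy–Schwarz inequality, as in the decoupling of [16], give

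$$|Ee^{itY}|^4\le Ee^{it\Delta_1\Delta_2Y}.$$

Since $\sum\sigma_l=0$, the variable $Y$ depends only on the wave within $4r$ of the circle. A piece of size $r$ survives both differences only if it is near a cone of each family. Such pieces lie within $O(\delta^{1/4}R)$ of the top. There the circle is nearly horizontal, and the cones at $x_i$ reach these pieces only in the disc $B_i=B(x_i,Cr)$.

Thus, w.o.p., $\Delta_1\Delta_2Y=\sum_iZ_i$, where $Z_i$ depends on $\Psi_*|_{B_i}$ and on the inner parts at $x_i$ with their copies. The $Z_i$ are independent given $\Psi_*$. The functions $\varphi_i=E(e^{itZ_i}|\Psi_*)$ are averages of squared moduli, so they lie in $[0,1]$. By Lemma 3, $E\varphi_i\le1-\delta^{5/3}/3$.

It remains to bound $E\prod\varphi_i$. Each $g_{j,i}$ with its inner part removed has negligible covariance between different discs, since this holds for both $g_{j,i}$ and the inner part. Split $\Psi_1$, by a smooth partition of unity, into independent waves with angular width $\delta^3$. Directions from $B_i$ to $B_{i'}$ make the angle $(i+i')\delta^2/2+O(\delta^3)$ with the horizontal. By (E), each of these waves therefore links only pairs with one value of $i+i'$, and such pairs are disjoint.

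After the coupling in (E), the $\varphi_i$ are functions of independent variables, each of which enters at most two of them. In this situation Finner's inequality [17] states that $E\prod\varphi_i\le\prod(E\varphi_i^2)^{1/2}$. The right side is at most $\exp(-c\delta^{-1/12})$. ∎

The last step restores the large domains. Let $Q_0=[0,r/2]^2$ and $v=u/\delta$. For a square $Q\subset Q_0$ of side $s\ge v$, expand

$$E\Big|\int_Qe^{itS(z)}dz\Big|^{2p}$$

as an integral over $z_1,\dots,z_{2p}$. By Lemma 4, only configurations without an isolated point contribute. Their volume is at most $C_p(sv)^{2p}$. As $p$ is arbitrary,

$$\int_Qe^{itS(z)}dz\prec sv,\tag{14}$$

simultaneously for all dyadic subsquares of $Q_0$ with side at least $v$.

Let $A(z)$ count the domains of diameter above $r$ inside $B(z,R)$, and put $w=e^{itA}$. For each domain, the set of $z$ for which it is counted is convex, so its perimeter in $Q_0$ is at most $2r$. By Lemma 1, the total variation of $w$ on $Q_0$ satisfies

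$$\mathcal V\prec t\,r\cdot R^2r^{-1-\gamma}.$$

Let $w_s$ be obtained by averaging $w$ over the dyadic squares of side $s$. Poincaré's inequality gives $\|w-w_s\|_{L^1}\le Cs\mathcal V$. The function $w_s-w_{2s}$ is constant on squares of side $s$, so (14) yields

$$\int_{Q_0}e^{itS}(w_s-w_{2s})\prec\frac vs\,\|w_s-w_{2s}\|_{L^1}\le Cv\mathcal V .$$

At the finest scale $s\asymp v$, the remainder $w-w_s$ has $L^1$ norm at most $Cv\mathcal V$. The constant term contributes $\prec rv$. There are only $O(\log R)$ scales.

Finally, $S(z)+A(z)$ has the law of $n$ for every $z$. Therefore

$$|Ee^{itn}|=\frac1{|Q_0|}\Big|E\int_{Q_0}e^{itS}w\Big|\prec\frac1{\delta t^2r^2}\big(1+tR^2r^{-1-\gamma}\big).$$

If $u/\delta>r/2$, the right side is at least $1/2$ and the bound is trivial. Since $r\ge cR\delta^{5+3K}$ and $\kappa$ can be taken arbitrarily small, we have proved the main result of this letter.

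**Theorem.** *Let $n$ be the number of nodal domains of (1) inside $B(0,R)$, and let $\gamma=10^{-3}$. For every $\epsilon>0$ there is $C_\epsilon$ such that, for all $R\ge1$ and $0<|t|\le\pi$,*

$$|Ee^{itn}|\le C_\epsilon R^\epsilon\Big(\frac1{R^2t^2}+\frac1{R^{1+\gamma}|t|}\Big).\tag{15}$$

The bounds announced at the start follow from

$$P(n=k)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-itk}\,Ee^{itn}\,dt .$$

Use the bound 1 for $|t|\le1/R$ and (15) elsewhere. This gives (3). Inserting the factor $|e^{-itj}-1|\le\min(2,|jt|)$ gives (4). The terms $R^{-1}$ and $|j|R^{-2}$ match the height and the slope of the Gaussian (2).

Evaluating (15) at the multiples of $2\pi/q$ gives, for $q\le R$ and every residue $b$,

$$\big|\,q\,P(n\equiv b\bmod q)-1\big|\le C_\epsilon R^\epsilon\Big(\frac{q^2}{R^2}+\frac q{R^{1+\gamma}}\Big).$$

So $n$ is asymptotically equidistributed modulo every $q\le R^{1-\epsilon}$. Moreover, by (3), any set of integers that carries a fixed positive probability has at least $R^{1-o(1)}$ elements. In particular $\operatorname{Var}n\ge R^{2-o(1)}$.

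In summary, the nodal count of the random wave is at least as widely spread as the percolation model predicts, and it is smooth down to single integers, with a loss of only $R^\epsilon$. The proof uses no assumption about percolation. It does not establish the Gaussian shape, the constants in (2), or a lower bound on $\max_kP(n=k)$ matching (3). By Chebyshev's inequality, the last would follow from the predicted upper bound $\operatorname{Var}n\le R^{2+o(1)}$.

---

[1] E. Bogomolny and C. Schmit, Phys. Rev. Lett. **88**, 114102 (2002).

[2] G. Blum, S. Gnutzmann and U. Smilansky, Phys. Rev. Lett. **88**, 114101 (2002).

[3] M. V. Berry, J. Phys. A **10**, 2083 (1977).

[4] F. Nazarov and M. Sodin, Amer. J. Math. **131**, 1337 (2009); Zh. Mat. Fiz. Anal. Geom. **12**, 205 (2016).

[5] D. Beliaev and Z. Kereta, arXiv:1310.2747, and the computations of M. Nastasescu and K. Konrad discussed there.

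[6] F. Nazarov and M. Sodin, J. Math. Phys. **61** (2020), arXiv:2006.07730.

[7] D. Beliaev, M. McAuley and S. Muirhead, arXiv:1908.10708.

[8] D. Beliaev, M. McAuley and S. Muirhead, arXiv:2303.07823.

[9] D. Beliaev, M. McAuley and S. Muirhead, Ann. Probab. **52**, 882 (2024); M. McAuley, arXiv:2601.04002.

[10] M. D. Penrose and Y. Peres, arXiv:1006.3523.

[11] R. T. Powers and E. Størmer, Commun. Math. Phys. **16**, 1 (1970).

[12] M. Aizenman and A. Burchard, Duke Math. J. **99**, 419 (1999).

[13] C. Borell, Invent. Math. **30**, 207 (1975).

[14] M. Aizenman, H. Kesten and C. M. Newman, Commun. Math. Phys. **111**, 505 (1987).

[15] O. Schramm and J. E. Steif, Ann. of Math. **171**, 619 (2010).

[16] K. Costello, T. Tao and V. Vu, Duke Math. J. **135**, 395 (2006).

[17] H. Finner, Ann. Probab. **20**, 1893 (1992).
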